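\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\stir}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{NNTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Convention}[Theorem]{Convention}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

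\title[Square-tiled surfaces in strata of large genus]
{Random square-tiled surfaces in strata of large genus:
number of cylinders, heights, Masur--Veech volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the joint law of the number and the heights of the horizontal
cylinders of a random square-tiled surface of large genus, uniformly
over all non-hyperelliptic components of all strata of Abelian and of
holomorphic quadratic differentials. In an Abelian component of
dimension $d$, the probability of having $k=O(\log d)$ cylinders equals
the probability that a permutation of $d$ elements has $k$ cycles, up
to a factor $1+O(1/d)$. This error term is optimal.

We also prove the conjecture of Aggarwal, Delecroix, Goujard, Zograf
and Zorich on the large genus asymptotics of the Masur--Veech volumes
of strata of quadratic differentials.
\end{abstract}

\maketitle
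\tableofcontents

\section*{Introduction}

\noindent\textbf{Cylinders of a random square-tiled surface.}
The Masur--Veech volume of a stratum is the leading coefficient in the
count of its square-tiled surfaces, and each of these surfaces
decomposes into maximal horizontal cylinders. V.~Delecroix,
\'E.~Goujard, P.~Zograf and A.~Zorich proved in~\cite{DGZZ1} that the
surfaces with a prescribed decomposition equidistribute in every
connected component $\cC$ of a stratum. This defines the probability
$p_k(\cC)$ of having $k$ cylinders. Their counting theorem concerns
$k=1$: in a stratum $\cH(m_1,\dots,m_r)$ of dimension $d$, one-cylinder
surfaces contribute $\frac4{d\prod(m_i+1)}(1+O(1/d))$ to the volume.
\medskip

\noindent\textbf{Known results in large genus.}
The asymptotics of the volumes of Abelian strata was proved by
A.~Aggarwal~\cite{Ag1} and by D.~Chen, M.~M\"oller, A.~Sauvaget and
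D.~Zagier~\cite{CMSZ}. It gives $p_1\sim1/d$, see~\cite{DGZZ2}. Beyond
$k=1$, two families of strata have been treated.
I.~Yakovlev~\cite{Ya} found an exact generating function for
$\cH(2g-2)$. For $\cQ(1^{4g-4})$, the asymptotic law of the number and
the heights of the cylinders was obtained in~\cite{DGZZ3}, using
Aggarwal's estimates of intersection numbers~\cite{Ag2}. A uniform
mod-Poisson law for the number of cylinders in all non-hyperelliptic
components, Abelian and quadratic, is conjectured in~\cite{DGZZ3}.

For quadratic differentials even the volume asymptotics, conjectured
in~\cite{ADGZZ}, was known only for strata with simple zeroes and
simple poles~\cite{Ag2}. See~\cite{DGY,MP} for recent work on other
strata, and~\cite{RZ}, where the conjecture is described as open.
\medskip

\noindent\textbf{All strata and any number of cylinders.}
We prove the uniform mod-Poisson law in Theorem~\ref{th:cyl}. It holds
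on every compact subset of the complex plane, includes the heights, and
has an optimal error term. We prove the volume conjecture
of~\cite{ADGZZ} in Theorem~\ref{th:vol}, allowing $d^\eta$ simple poles
for a small $\eta>0$ in place of the conjectured $\log g$. Strata with
more poles are not covered, and the error term obtained in the presence
of poles is not claimed to be optimal.
\medskip

\noindent\textbf{Method.}
The horizontal saddle connections form a ribbon graph whose faces are
paired by the cylinders, and paired faces have equal lengths. We regard
this graph as random. A.~Gamburd~\cite{Ga} and S.~Chmutov and
B.~Pittel~\cite{CP} used characters to show that the faces of a random
ribbon graph resemble the cycles of a random permutation; an approach by
exploration is developed in~\cite{BCP}. We use both kinds of argument.
Approximation in total variation does not suffice here, since the
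equalities of lengths form a very rare event.

We apply the Frobenius formula, used in~\cite{DGZZ1} for one cylinder,
to surfaces with a large but finite number of squares. This number is
large enough for the count to approximate the volume, and small enough
for the disconnected surfaces to be removed by crude bounds. We find
that the count hardly depends on how the total length of the long faces
is divided among them. The conditions on long faces can therefore be
dropped, and what remains is a local computation with short faces.
\medskip

\noindent\textbf{Structure of the paper.}
Section~\ref{s:main} states the results and reduces them to estimates
for a random ribbon graph. Section~\ref{s:tail} shows that surfaces
with many cylinders are negligible. Section~\ref{s:long} treats long
cylinders and the parity of the spin structure. Section~\ref{s:short}
treats short cylinders and completes the proof.

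\section{Main results}\label{s:main}

\subsection{Cylinders, heights and volumes}

\begin{Convention}
Strata $\cH(m_1,\dots,m_r)$ and $\cQ(d_1,\dots,d_r)$ have labeled
singularities and no marked points. We put $\theta=1$ in the Abelian
case and $\theta=\frac12$ in the quadratic case. We write $d$ for the
complex dimension and $\mu$ for the number of simple poles. Volumes are
normalized as in~\cite{DGZZ1,ADGZZ}: the number of square-tiled
surfaces with at most $A/\theta$ squares is asymptotic to
$\frac{\Vol}{2d}A^d$.
\end{Convention}

Let $\E_\cC$ be the limit, as $A\to\infty$, of the average over the
square-tiled surfaces in $\cC$ with at most $A$ squares. Let
$h_1,\dots,h_k$ be the heights of the maximal horizontal cylinders. For
a bounded complex sequence $\bu=(u_1,u_2,\dots)$ put
\[
v=\theta u_1,\qquad
\Pi(\bu)=\prod_{h\ge2}\Big(\frac{h^2}{h^2-1}\Big)^{\theta(u_h-u_1)} .
\]

\begin{Theorem}\label{th:cyl}
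Let $R\ge1$. Uniformly over all $\bu$ with $\sup|u_h|\le R$ and all
non-hyperelliptic components $\cC$ of strata of Abelian or holomorphic
quadratic differentials,
\[
\E_\cC\big(u_{h_1}\cdots u_{h_k}\big)=
d^{\,v-\theta}\left(\frac{\Gamma(\theta)}{\Gamma(v)}\,\Pi(\bu)
+O\Big(\frac1d\Big)\right).
\]
There is $\eta=\eta(R)>0$ such that the formula holds for
$\mu\le d^\eta$ with $O(d^{-1/2})$ in place of $O(1/d)$.
\end{Theorem}

For a constant sequence the theorem reads
\[
\sum_k p_k(\cC)\,u^k=
d^{\,\theta(u-1)}\left(\frac{\Gamma(\theta)}{\Gamma(\theta u)}
+O\Big(\frac1d\Big)\right),
\]
which is the mod-Poisson convergence mentioned above. Taking $u_1=1$
shows that the numbers of cylinders of heights $h=2,3,\dots$ converge
to independent Poisson variables with means
$\theta\log\frac{h^2}{h^2-1}$. Let $\stir dk$ be the number of
permutations of $d$ elements with $k$ cycles.

\begin{Corollary}\label{cor:local}
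Fix $x>0$. Uniformly over non-hyperelliptic components with $\mu=0$ and
over $1\le k\le x\log d$,
\[
p_k(\cC)=\frac{\theta^k\stir dk}{\theta(\theta+1)\cdots(\theta+d-1)}
\left(1+O\Big(\frac1d\Big)\right).
\]
\end{Corollary}

\begin{Theorem}\label{th:vol}
Uniformly over strata of holomorphic quadratic differentials,
\[
\Vol\cQ(d_1,\dots,d_r)=\frac4\pi\prod_{i=1}^r\frac{2^{d_i+2}}{d_i+2}
\cdot\left(1+O\Big(\frac1d\Big)\right).
\]
There is $\eta>0$ such that the formula holds for $\mu\le d^\eta$ with
$O(d^{-1/2})$ in place of $O(1/d)$.
\end{Theorem}

A marked point doubles both sides of this formula, so
Theorem~\ref{th:vol} contains~\cite[Conjecture~1]{ADGZZ}.

\begin{Remark}
For $\cH(1^{2g-2})$ one has $d\,p_1=1+\frac{\pi^2-6}{24g}+o(1/g)$,
see~\cite{DGZZ1}. Hence the error $O(1/d)$ in Theorem~\ref{th:cyl} and
Corollary~\ref{cor:local} cannot be improved. By the equidistribution
theorem for interval exchanges in~\cite{DGZZ1}, the corollary also
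gives the law of the number of bands of a random integer interval
exchange, for every permutation in the Rauzy class of $\cC$.
\end{Remark}

\subsection{Separatrix diagrams as random ribbon graphs}

Put $\kappa_i=2m_i+2$ or $\kappa_i=d_i+2$, and $2n=\sum\kappa_i$. Then
$d=n+2\theta-1$ and $n-r=2g-2$. No $\kappa_i$ equals $2$, and exactly
$\mu$ of them equal $1$.

Fix a set $X$ of $2n$ half-edges and a permutation $\rho$ of $X$ whose
cycles, the \emph{vertices}, have lengths $\kappa_i$. In the Abelian
case split $X$ into two halves $X^\pm$ exchanged by $\rho$. In the
quadratic case put $X^+=X^-=X$. Let $\nu=|X^\pm|=n/\theta$. A
\emph{matching} is a fixed point free involution $\alpha$ with
$\alpha(X^+)=X^-$. The number $\mathfrak m$ of matchings is $n!$ or
$(2n-1)!!$ respectively, and a random matching is always uniform.

The cycles of $\alpha$ are the \emph{edges} of a ribbon graph, and the
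cycles of $\rho\alpha$ are its \emph{faces}. The number $F$ of faces is
even, because $n-r$ is even. In the Abelian case each face lies in
$X^+$ or in $X^-$, which gives it a sign. A face $f$ has a
\emph{degree} $a_f=|f|$. Given edge lengths $\ell_e$, it also has a
\emph{length} $w_f$, the sum of the lengths of its $a_f$ sides.

A \emph{diagram} $D$ with $k$ cylinders is a matching with $2k$ faces
numbered $1^\pm,\dots,k^\pm$, where $j^\pm\subset X^\pm$. It is
\emph{admissible} if joining each $j^+$ to $j^-$ by a cylinder gives a
connected surface whose horizontal foliation, in the quadratic case, is
non-orientable. Let $C_D\subset\R_{>0}^n$ be the cone given by the
equations $w_{j^+}=w_{j^-}$, and denote the common value by $w_j$. On
this cone $\sum w_j=\sum\ell_e$.

The equations have the form $\sum\ell_e\beta_e=0$ with
$\beta_e=\pm\mathbf e_i\pm\mathbf e_j\in\Z^k$. Let $D$ be admissible,
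and choose $k-1$ edges forming a spanning tree of the adjacency graph
of the cylinders. After changing signs of coordinates, their vectors
$\beta_e$ have zero coordinate sum. The foliation is orientable exactly
when all $\beta_e$ then have zero sum. If it is not, add one edge with
sum $\pm2$. We call the chosen edges \emph{basic}. Their vectors are
independent, and every $\beta_e$ is a combination of them with
coefficients in $\{0,\pm1,\pm2\}$. So the other $d-k$ lengths are
\emph{free coordinates} on $C_D$, in which integer metrics are integer
points. Let $d\ell$ be the Lebesgue measure in these coordinates. Put
\[
\varphi(w)=w\sum_{h\ge1}u_he^{-hw},\qquad
\cZ_k(\bu)=\frac{\theta^k}{k!\,\mathfrak m}\sum_D
\int_{C_D}\prod_{j=1}^k\varphi(w_j)\,d\ell,\qquad
\cZ=\sum_k\cZ_k ,
\]
where $D$ runs over admissible diagrams with $k$ cylinders.

A cylinder of perimeter $w$ has $w$ twists. Hence the number of
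surfaces with given $D$, given heights and at most $A$ squares is
asymptotic to $\frac{A^d}{d!}\int_{C_D}\prod w_je^{-h_jw_j}d\ell$. The
volume is the sum of these contributions over diagrams and
heights~\cite{DGZZ1}. Each surface has $k!/\theta^k$ numberings of its
faces and $\prod(\kappa_i/2\theta)$ labelings of its half-edges.
Writing $\one=(1,1,\dots)$, we get
\begin{equation}\label{eq:vol}
\Vol\cH=\frac{2\,\cZ(\one)}{\prod(m_i+1)},\qquad
\Vol\cQ=2n\binom{2n}{n}\frac{\cZ(\one)}{\prod(d_i+2)} .
\end{equation}
Likewise $\E_\cC(u_{h_1}\cdots u_{h_k})=\cZ_\cC(\bu)/\cZ_\cC(\one)$,
where $\cZ_\cC$ includes only the diagrams of $\cC$.

From now on $\sup|u_h|\le R$, $\mu\le n^\eta$, and $n$ is large. The
letters $C,c$ denote positive constants depending only on $R$ and
$\eta$. A quantity is \emph{negligible} if it is $O(n^{-a})$ for every
$a$, and $\simeq$ means equality up to a negligible term.

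\begin{Theorem}\label{th:Z}
If $\mu=0$, then
\[
\cZ(\bu)=2n^{v-1}\left(\frac{\Pi(\bu)}{\Gamma(v)}+O\Big(\frac1n\Big)\right).
\]
If $\eta=\eta(R)$ is small enough, this holds for $\mu\le n^\eta$ with
$O(n^{-1/2})$ in place of $O(1/n)$.
\end{Theorem}

\begin{Proposition}\label{pr:spin}
For an Abelian stratum with all $m_i$ even, the contributions to
$\cZ(\bu)$ of the diagrams with even and with odd spin structure differ
by a negligible quantity.
\end{Proposition}

These statements are proved in sections~\ref{ss:end} and~\ref{ss:spin}
respectively.

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorems~\ref{th:cyl} and~\ref{th:vol}]
Theorem~\ref{th:vol} follows from~\eqref{eq:vol}, Theorem~\ref{th:Z}
and Stirling's formula, since $4^n=\prod2^{d_i+2}$.

By~\cite{KZ,La}, a stratum of large genus has exactly one
non-hyperelliptic component, unless it is Abelian with all $m_i$ even.
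In that case it has two, distinguished by the parity of the spin
structure. The volumes of hyperelliptic components are
explicit~\cite{AEZ,Go} and are at most $C^d/d!$. As $k\le d$, these
components contribute negligibly to $\cZ(\bu)$. Thus
$\cZ_\cC\simeq\cZ$ or, by Proposition~\ref{pr:spin},
$\cZ_\cC\simeq\frac12\cZ$. Now apply Theorem~\ref{th:Z} to $\bu$ and to
$\one$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $\Delta(u)=\sum p_ku^k-\prod_{i=0}^{d-1}\frac{\theta u+i}{\theta+i}$.
By Theorem~\ref{th:cyl} and Stirling's formula, the entire function
$d^{-\theta(u-1)}\Delta(u)$ is $O(1/d)$ on every disc. It vanishes at
$0$, so it is $O(|u|/d)$. This settles $k=1$. For $k\ge2$, Cauchy's
formula on the circle $|u|=(k-1)/(\theta\log d)$ bounds the coefficient
of $u^k$ in $\Delta$ by $O\big(d^{-\theta-1}(\theta\log d)^{k-1}/(k-1)!\big)$.
It remains to use that $\stir dk\asymp(d-1)!\,(\log d)^{k-1}/(k-1)!$
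uniformly for $k\le x\log d$, see~\cite{Hw}.
\end{proof}

\section{Contribution of surfaces with many cylinders}\label{s:tail}

\begin{Proposition}\label{pr:tail}
If $k\ge n^{2\eta}$, then $\cZ_k(\one)\le k^{-k/5}$. In particular,
$\sum_{k\ge n^{2\eta}}R^k\cZ_k(\one)$ is negligible.
\end{Proposition}

\subsection{Faces of a random ribbon graph}

For a set $I$ of vertices put $n_I=\frac12\sum_{i\in I}\kappa_i$. If
$\pi_1,\dots,\pi_m\ge0$ have sum $1$ and maximum $\pi_*$, then
\begin{equation}\label{eq:power}
\prod_{i\in I}\ \sum_{j}\pi_j^{\kappa_i/2}\le m^\mu\,\pi_*^{\,n_I/3}.
\end{equation}
Indeed, a factor with $\kappa_i\ge3$ is at most
$\pi_*^{\kappa_i/2-1}\le\pi_*^{\kappa_i/6}$, and a factor with
$\kappa_i=1$ is at most $\sqrt m\le m\pi_*^{1/6}$.

\begin{Lemma}\label{lm:faces}
For $x\ge1$ one has $\E\,x^F\le x^{\mu/2}\exp\big(6x^{3/2}(1+\log n)\big)$.
\end{Lemma}

\begin{proof}
We use Tutte's recursion, allowing arbitrary valences. Match one
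half-edge and remove the resulting edge. Either two vertices of
valences $a,b$ merge into one of valence $a+b-2$, or a vertex of
valence $a$ splits into two of total valence $a-2$. A vertex of valence
$0$ stands for a completed face. Give a vertex the weight $x$ if its
valence is $0$, the weight $\sqrt x$ if it is $1$ or $2$, and the
weight $1$ otherwise. The product of the weights starts at $x^{\mu/2}$
and ends at $x^F$.

Always take the half-edge at a vertex of valence $2$ if there is one,
and otherwise at a vertex of valence $1$ if there is one. Then no merge
increases the product. At most six splittings increase it, each by a
factor of at most $x^{3/2}$. When $i$ edges remain, there are at least
$i$ possible partners. Hence
$\E\,x^F\le x^{\mu/2}\prod_{i\le n}(1+6x^{3/2}/i)$.
\end{proof}

For $U\subset X^+$ and $V\subset X^-$ let $e(U,V)$ be the number of
half-edges of $U$ matched into $V$.

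\begin{Lemma}\label{lm:mix}
Let $t>0$. Outside an event of probability at most $n^C4^\mu e^{-t/6}$,
all unions of faces $U\subset X^+$, $V\subset X^-$ satisfy
\[
\big|\sqrt{e(U,V)}-\sqrt{|U||V|/\nu}\,\big|\le4\sqrt t .
\]
\end{Lemma}

\begin{proof}
Color $X$ with four colors according to membership in $U$ and $V$. Say
that $x$ has type $(i,j)$ if $x$ has color $i$ and $\rho x$ has color
$j$. A coloring is constant on faces exactly when $\alpha$ matches type
$(i,j)$ with type $(j,i)$. In that case $\rho x$ and $\alpha x$ have
the same color. Let $n_{ij}$ be the number of elements of $X^+$ of type
$(i,j)$, and let $Q=(\sqrt{n_{ij}/\nu})$. In the quadratic case only
symmetric $Q$ occur. The singular values $s_1\ge\dots\ge s_4$ of $Q$
satisfy $\sum s_j^2=1$.

A given coloring is constant on faces with probability at most
\[
\frac{\prod n_{ij}!}{n!}\qquad\text{or}\qquad
\frac{\prod_{i<j}n_{ij}!\,\prod_i(n_{ii}-1)!!}{(2n-1)!!}
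\]
respectively. By Stirling's formula this is at most $n^C$ times a
product over $X$, in which a half-edge of type $(i,j)$ contributes
$Q_{ij}$ if it is in $X^+$ and $Q_{ji}$ otherwise. The sum of this
product over all colorings factors over the vertices into traces, each
at most $\sum_js_j^{\kappa_i}$. By~\eqref{eq:power}, a given $Q$ thus
occurs with probability at most $n^C4^\mu s_1^{2n/3}$. There are at
most $n^C$ matrices $Q$, so we may assume that $1-s_1^2\le t/\nu$ for
all those that occur.

Then $Q$ is within $\sqrt{t/\nu}$, in the Frobenius norm, of a rank one
matrix of norm at most $1$. For a rank one matrix, the norm of a block
times the total norm equals the norm of its rows times the norm of its
columns. Apply this to the block with rows $U$ and columns $V$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:tail}}

\noindent\textbf{Relaxing the equations.}
Let the $\ell_e$ be independent exponential variables of mean $1$.
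Adding a number in $[0,1]$ to the length of each basic edge embeds the
product of $C_D$ and a unit cube into $\R^n_{>0}$, preserving measure.
Since $\varphi(w)\le(1+w)e^{-w}$ for $\bu=\one$,
\[
\int_{C_D}\prod\varphi(w_j)\,d\ell\le
e^k\,\E\Big[\prod(1+w_{j^+})\ ;\ \sum|w_{j^+}-w_{j^-}|\le2k\Big].
\]
Put $c_f=\lceil w_f\rceil$. Then $\sum|c_{j^+}-c_{j^-}|\le3k$, which
gives $\prod(1+w_{j^+})\le C^k\prod c_{j^-}$. Therefore
\begin{equation}\label{eq:relax}
\cZ_k(\one)\le\frac{C^k}{k!}\sum_{(c_f)}\frac1{\prod_jc_{j^+}}\cdot
\E\big[\#(c_f)\big]\prod_fc_f ,
\end{equation}
where $(c_f)$ runs over the vectors with $\sum|c_{j^+}-c_{j^-}|\le3k$,
and $\#(c_f)$ is the number of numberings of all the faces with these
rounded lengths.

Let $t=k\log^2n$. Call $(\alpha,\ell)$ \emph{typical} if the conclusion
of Lemma~\ref{lm:mix} holds and every set of at most $2k$ edges has
total length at most $t$. The second condition fails with probability
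at most $n^{Ck}e^{-t/2}$. By Cauchy--Schwarz, atypical pairs contribute
at most $n^{Ck}e^{-t/12}\le k^{-k}$ to~\eqref{eq:relax}. We keep only
typical pairs. Then $c_f\le n^3$, and the sum of $1/\prod c_{j^+}$ over
the possible vectors is at most $(C\log n)^k$. With $\delta=\eta/100$
we have $n^{10\delta k}\le k^{k/20}$, so it suffices to prove
\begin{equation}\label{eq:goal}
\E\big[\#(c_f)\,;\text{ typical}\big]\prod_fc_f\le
(\log n)^{Ck}\,n^{10\delta k}\,k^{2k/3}.
\end{equation}

\noindent\textbf{Three kinds of faces.}
Suppose first that $t\le\delta^2\nu/64$. Let $U$ be the union of the
$2\lceil\delta k\rceil$ faces of largest degree; in the Abelian case
take the $\lceil\delta k\rceil$ largest of each sign. Then
$|U\cap X^\pm|\ge\delta\nu$. By Lemma~\ref{lm:mix}, at least
$\delta^2\nu/4$ half-edges in each of $X^\pm$ belong to edges with both
sides in $U$. For a face $f$ outside $U$, let $D_f$ be the number of
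its half-edges matched into $U$. Call $f$ \emph{regular} if
$D_f>\delta a_f/4$, and let $V$ be the union of the other faces outside
$U$. Lemma~\ref{lm:mix} gives $|V\cap X^\pm|\le64t/\delta$.

If $t>\delta^2\nu/64$, put $U=\emptyset$ and $V=X$. In both cases
$\sum_{f\subset V}a_f\le Ct$. Also $\sum_fc_f/a_f\le2k+2t$, because
$w_f/a_f$ is at most the length of the longest edge of $f$. The
inequality of arithmetic and geometric means now gives
\begin{equation}\label{eq:amgm}
\prod_fc_f\le(\log n)^{Ck}\,n^{6\lceil\delta k\rceil}
\prod_{f\text{ regular}}D_f .
\end{equation}
The last product counts the ways to choose, for each regular face, a
half-edge $y\in U$ matched into it.
\smallskip

\noindent\textbf{Exploration.}
We bound the expected number of numberings equipped with such choices.
There are at most $3^{2k}$ ways to decide which numbers go to which
kind of face. We then expose edges and their lengths in three stages.

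First choose and expose the $j\le2k$ numbered faces of $V$. There are
at most $j!\binom Fj\le j!\,x^{-j}(1+x)^F$ choices. By
Lemma~\ref{lm:faces} with $x=(k/\log n)^{2/3}$, the expected number of
choices is at most $(\log n)^{Ck}k^{2k/3}$.

Next take the regular faces one at a time. Choose $y$, in at most $2n$
ways, and walk along the face starting at $\rho y$, exposing edges as
they are met. The edge of $y$ has its sides in $f$ and in $U$, so it is
not exposed before the last step. At that step the current half-edge
has at least $\delta^2\nu/4$ possible partners and must choose $y$.
Moreover, the length walked, including the new edge, must lie in
$(c_f-1,c_f]$. Each new edge has an independent length with hazard rate
$1$, so the expected number of new edges ending in a given unit
interval is at most $1$. The partner is independent of the length.
Hence, conditionally on the past, the expected number of successful
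choices of $y$ is at most $2n\cdot4/(\delta^2\nu)\le8/\delta^2$.

Finally, the faces of $U$ can be numbered in at most
$(2n)^{2\lceil\delta k\rceil}$ ways. Together with~\eqref{eq:amgm},
this proves~\eqref{eq:goal}. \qed

\section{Long cylinders and the Frobenius formula}\label{s:long}

\subsection{Passing to a finite number of squares}

Choose an integer $K$ with $n^{2\eta}\le K\le n^{3\eta}$ and put
\[
\epsilon=e^{-K^2},\qquad q=e^{-\epsilon},\qquad L=K^{20},\qquad
\Lambda=\lceil L/\epsilon\rceil .
\]
In bounds of the form $L^C$, the exponent will depend on $R$ only. We
take $\eta$ so small that each of these finitely many powers is at most
$n^{1/10}$.

From now on the $\ell_e$ are independent positive integers, equal to
$a$ with probability $(1-q)q^{a-1}$. A face is \emph{short} if
$w_f<\Lambda$ and \emph{long} otherwise. Let $N=\sum\ell_e$, and let
$\cN$ be the event $n/2\le\epsilon N\le2n$. It fails with probability
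at most $e^{-cn}$.

A \emph{pairing} $P$ is a set of disjoint pairs of faces of equal
length, and of opposite signs in the Abelian case. If these lengths are
$w_1,w_2,\dots$, we put
\[
|P|=\sum w_j,\qquad \psi(P)=\prod\psi(w_j),\qquad
\psi(w)=w\sum_{h\ge1}u_hq^{(h-1)w}.
\]
We have $|\psi(w)|\le Rw/(1-q^w)\le R(w+1/\epsilon)$. Hence on $\cN$
\begin{equation}\label{eq:crude}
\sum_{P\text{ with at most }2K\text{ pairs}}|\psi(P)|\le e^{CK^3}.
\end{equation}

\begin{Lemma}\label{lm:riemann}
Uniformly for $k\le2K$,
\[
\cZ_k(\bu)\simeq\epsilon^{2\theta-1}\,\E\Big[\sum_P\psi(P)\ ;\ \cN\Big],
\]
where $P$ runs over the pairings of all faces into $k$ pairs that give
an admissible diagram. The same holds if diagrams are counted with
signs.
\end{Lemma}

\begin{proof}
Fix $D$ and let $\Phi=1_{C_D}\prod\varphi(w_j)$. Round the free
coordinates of $\ell$ up to $\epsilon\Z$ and call the result
$\tilde\ell$. Every $\ell_e$ and $w_j$ is an integer linear form in the
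free coordinates and changes by $O(n^2\epsilon)$. We may assume that no
$\ell_e$ vanishes identically, since otherwise $C_D$ is empty. Let $S$
be the sum of the free coordinates. Both $|\Phi(\ell)|$ and
$|\Phi(\tilde\ell)|$ are at most $(Cn(1+S))^ke^{-S}$.

For the probability measure $e^{-S}d\ell$, the set where some
$|\ell_e|\le\sqrt\epsilon$ has measure at most $2n\sqrt\epsilon$. Off
this set, $\ell\in C_D$ if and only if $\tilde\ell\in C_D$. There the
bound $|\varphi'(w)|\le C(1+1/w)(1+w)e^{-w}$ gives
\[
|\Phi(\ell)-\Phi(\tilde\ell)|\le n^3\sqrt\epsilon\,(Cn(1+S))^ke^{-S}.
\]
By Cauchy--Schwarz, $\int\Phi(\ell)d\ell$ differs by at most
$\epsilon^{1/4}n^{Ck}$ from
\[
\int\Phi(\tilde\ell)\,d\ell=
\epsilon^d\sum_{\ell\in C_D\cap\Z^n}q^N\prod\psi(w_j).
\]
Here $\epsilon^nq^N$ is the probability of $\ell$ up to a factor
$1+O(n\epsilon)$, and $d-n=2\theta-1$. A matching gives at most $(2k)!$
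diagrams, so the total error is negligible. By Cauchy--Schwarz again,
the complement of $\cN$ contributes at most $e^{CK^3-cn}$.
\end{proof}

\subsection{Gluings of polygons}

The facts about characters used below can be found
in~\cite[Chapter~I]{Mac}.

\begin{Lemma}\label{lm:char}
Let $\lambda$ be a partition of $M$ with $f$ diagonal boxes. Let
$a_1,\dots,a_{2f}$ be the arm and leg lengths of these boxes, each
increased by $\frac12$, so that $\sum a_j=M$. For every cycle type
$\varrho$ and all $t_j>0$,
\[
|\chi^\lambda(\varrho)|\le M^{4f}\prod_jt_j^{-a_j}\,
\prod_i\sum_jt_j^{\varrho_i},
\qquad
\dim\lambda\ge(7M)^{-f^2}\prod_j\Big(\frac{a_j}M\Big)^{-a_j}.
\]
Moreover, $\chi^\lambda(\varrho)=0$ if $\varrho$ has fewer than $f$
parts.
\end{Lemma}

\begin{proof}
By the Murnaghan--Nakayama rule, $|\chi^\lambda(\varrho)|$ is at most
the number of ways to remove rim hooks of lengths
$\varrho_1,\varrho_2,\dots$ in turn. A removal either decreases one
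coordinate $a_j$ by $\varrho_i$, or deletes two coordinates $j,j'$
whose current values $a,a'$ have sum $\varrho_i$. The second case
occurs exactly $f$ times. Give these moves the weights
$t_j^{\varrho_i}$ and $t_j^at_{j'}^{a'}$. Every complete sequence has
weight $\prod t_j^{a_j}$. At step $i$ the moves of the first kind have
total weight at most $\sum_jt_j^{\varrho_i}$, and those of the second
kind at most $f^2M$ times this. The steps of the second kind can be
chosen in at most $M^f$ ways. This proves the first bound.

The hook formula in Frobenius coordinates gives
$\dim\lambda\ge M!\,M^{-f^2}/\prod(a_j-\frac12)!$. Now use
$M!\ge(M/e)^M$ and $(a-\frac12)!\le\sqrt{2\pi}(a/e)^a$.
\end{proof}

Let $w$ be a list of positive integers, with signs in the Abelian case.
Put $N=\frac12\sum w_f$ and $M=N/\theta$. We consider only lists with
at most $K^4$ entries and with $M\le4n/\epsilon$. We write $\cB$ for
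any factor of size $e^{O(K^{10})}$.

Take numbered, rooted, oriented polygons with $w_f$ sides. For a set
$I$ of vertices, let $G_I(w)$ count the following \emph{gluings}. The
sides are glued in pairs, of opposite signs in the Abelian case, to
form a closed oriented surface, possibly disconnected. The half-edges
at its vertices of valence other than $2$ are then identified with
those of $I$, respecting $\rho$ and the signs. Let $G^\circ_I(w)$ count
the connected gluings.

Call two lists \emph{equivalent} if they have the same short entries,
the same sum of long entries (for each sign), and positive numbers of
long entries of the same parity.

\begin{Lemma}\label{lm:G}
One has $G_I(w)\le\cB M^{n_I}$. For equivalent lists,
\[
|G_I(w)-G_I(\tilde w)|\le\cB\,(M-\Lambda/3)^{n_I}.
\]
\end{Lemma}

\begin{proof}
We may assume that $N\ge n_I$ are integers and, in the Abelian case,
that the sublists $w^\pm$ of each sign have sum $N$. Otherwise there
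are no gluings. Let $\kappa=(\kappa_i)_{i\in I}$. In the Abelian and
quadratic cases respectively, the Frobenius formula gives
\begin{align*}
G_I(w)&=\frac{N!}{(N-n_I)!}\sum_{\lambda\vdash M}
\chi^\lambda(w^+)\chi^\lambda(w^-)\,
\frac{\chi^\lambda(\kappa/2,1^{N-n_I})}{\dim\lambda},\\
G_I(w)&=\frac{2^{n_I}N!}{(N-n_I)!}\,\frac{\binom{2N}N}{4^N}
\sum_{\lambda\vdash M}\chi^\lambda(w)\,
\frac{\chi^\lambda(2^N)\,\chi^\lambda(\kappa,2^{N-n_I})}{\dim\lambda}.
\end{align*}
Both prefactors are at most $M^{n_I}$. Only partitions with at most
$K^4$ diagonal boxes contribute, and there are at most $\cB$ of them.
The characters of $w$ and $w^\pm$ are at most $\cB$ in absolute value,
since their squares are bounded by the orders of the centralizers.

Put $\pi_j=a_j/M$. Apply Lemma~\ref{lm:char} with $t_j=\pi_j$ in the
first case and $t_j=\sqrt{\pi_j}$ in the second. In both cases the last
fraction has absolute value at most
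\[
\cB\prod_{i\in I}\sum_j\pi_j^{\kappa_i/2}\le\cB\,\pi_*^{\,n_I/3},
\]
by~\eqref{eq:power}. This proves the first bound. If the first row and
the first column of $\lambda$ both have at most $M-\Lambda$ boxes, then
$M\pi_*^{1/3}\le M-\Lambda/3$. These partitions are thus absorbed by
the second bound.

Suppose that $\lambda_1>M-\Lambda$. The Jacobi--Trudi formula writes
$\chi^\lambda$ as a combination of permutation characters of Young
subgroups having a block of size at least $\lambda_1$. A cycle of
length at least $\Lambda$ can only lie in that block. So $\chi^\lambda$
depends only on the short cycles. Transposing $\lambda$ multiplies the
character by the sign. Hence all remaining partitions contribute
equally for $w$ and $\tilde w$.
\end{proof}

\subsection{The count does not depend on the long faces}

A pairing of short faces is \emph{open} if no non-empty set of its
pairs has all its half-edges matched among themselves. Let
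$s=(s_1,s_1,\dots,s_j,s_j)$ be a list of short lengths grouped in
pairs, and let $l$ be a list of long lengths. Consider the numberings
of all faces of the random graph with lengths $(s,l)$, for which the
short pairs form an open pairing and all long faces lie in one
connected component of the graph. Let $T(s,l)$ be the expected number
of such numberings, multiplied by the product of all entries of
$(s,l)$.

\begin{Proposition}\label{pr:merge}
If $(s,l)$ and $(s,\tilde l)$ are equivalent, then
$|T(s,l)-T(s,\tilde l)|\le e^{-L/20}$. Moreover, the probability that
$\cN$ holds, $F\le K^4$, and two long faces lie in different components
is at most $e^{-L/20}$.
\end{Proposition}

\begin{proof}
For $x\ge y\ge0$ with $x>0$, inequality~\eqref{eq:power} gives
\begin{equation}\label{eq:binom}
\sum_{J\subset I}x^{n_J}y^{n_I-n_J}
=\prod_{i\in I}(x^{\kappa_i/2}+y^{\kappa_i/2})
\le2^\mu\,(x+y-y/3)^{n_I}.
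\end{equation}
A gluing with long faces in two components splits into two gluings,
each with $M\ge\Lambda$. By Lemma~\ref{lm:G} and~\eqref{eq:binom},
there are at most $\cB(M-\Lambda/3)^{n_I}$ such gluings. So, for any
list $s$ of short lengths,
\[
G_I(s,l)=\sum_{s'\subset s}\sum_{J\subset I}
G^\circ_J(s',l)\,G_{I\setminus J}(s\setminus s')
+O\big(\cB(M-\Lambda/3)^{n_I}\big).
\]
The terms with $s'=s$ add up to $G_I^\circ(s,l)$. Let $\Delta_i$ be the
maximum of
$|G^\circ_I(s,l)-G^\circ_I(s,\tilde l)|/(M-\Lambda/3)^{n_I}$ over all
$I$ and all equivalent lists with at most $i$ short entries. Subtract
the identities for $l$ and $\tilde l$. Lemma~\ref{lm:G}
and~\eqref{eq:binom} give $\Delta_0\le\cB$ and
$\Delta_i\le\cB(1+\Delta_{i-1})$. Hence $\Delta_i\le e^{CK^{14}}$.

Erasing bivalent vertices identifies the gluings in which no component
is entirely bivalent with integer metric ribbon graphs having numbered
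faces and a marked unit side in each face. Therefore, with $I$ the set
of all vertices,
\[
T(s,l)=\frac{(1-q)^nq^{N-n}}{\mathfrak m}
\sum_{s'\subset s}\ \sum_{\emptyset\ne J\subset I}
G^\circ_J(s',l)\,\Theta(s,s',J).
\]
Here $\Theta\le G_{I\setminus J}(s\setminus s')$ counts the gluings of
the remaining polygons that have no entirely bivalent component and
leave the pairing open. It does not depend on $l$, because a set of
pairs violating openness cannot meet the component of the long faces.
Since $(\epsilon N)^ne^{-\epsilon N}\le n!$ and
$\theta^{-n}n!\le2n\,\mathfrak m$, we have
\begin{equation}\label{eq:factor}
\frac{(1-q)^nq^{N-n}}{\mathfrak m}\le Cn\,M^{-n}.
\end{equation}
Using~\eqref{eq:binom} once more, we bound the difference in the
statement by $e^{CK^{14}}(1-\Lambda/3M)^n\le e^{CK^{14}-L/12}$. The
second claim follows from~\eqref{eq:factor} and the bound on split
gluings, as there are at most $\cB$ lists.
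\end{proof}

\subsection{Parity of the spin structure}\label{ss:spin}

Let $\widetilde{\mathfrak S}_N$ be the preimage of the symmetric group
in $\operatorname{Pin}(N)$. The transposition $(x\,y)$ lifts to the
unit vector $[x,y]=(\mathbf e_x-\mathbf e_y)/\sqrt2$, whose square is
$1$. We use the following case of a theorem of J.-P.~Serre~\cite{Se};
see~\cite{EOP} for a related description of the parity.

\begin{NNTheorem}[Serre]
Consider a cover of the torus of degree $N$, branched over one point,
with monodromies $\sigma,\gamma$ and odd ramification indices $e_i$.
The parity of its spin structure is
\[
N+1+\delta_1+\delta_2+\sum(e_i^2-1)/8\pmod2 .
\]
Here $\delta_1=1$ if $\sigma$ and $\gamma$ are both even, $\delta_2=1$
if the commutator of their lifts has even order, and otherwise these
numbers are $0$.
\end{NNTheorem}

Both sides are additive under disjoint union, so the cover may be
disconnected.

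\begin{proof}[Proof of Proposition~\ref{pr:spin}]
Fix $\sigma\in\mathfrak S_N$ with $k\le K$ cycles, of lengths
$w_1,\dots,w_k$, where $N\le2n/\epsilon$. Its centralizer has order
$z\le(kN)^k$. Let $I$ be a set of vertices. For an injection $\iota$ of
its $n_I$ positive half-edges into $\{1,\dots,N\}$, let $\pi_\iota$ be
$\iota\rho^2\iota^{-1}$ extended by the identity. A pair
$(\iota,\gamma)$ with $\gamma\sigma\gamma^{-1}=\pi_\iota\sigma$ is a
square-tiled surface made of $k$ horizontal strips, with zeroes $I$.
Let $S_I$ be the sum of $(-1)^{\text{parity}}$ over these pairs. We
claim that
\begin{equation}\label{eq:signed}
|S_I|\le2z\,(c_0N)^{n_I},\qquad c_0=(3/4)^{1/4}.
\end{equation}

Lift each cycle $(x_1\dots x_e)$ of $\pi_\iota$ to
$[x_1,x_e]\cdots[x_1,x_2]$, and let $\tilde\pi_\iota$ be the product of
these lifts. As every $e$ is odd, this construction commutes with
conjugation. So $Y=\sum_\iota\tilde\pi_\iota$ is central, and the order
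of $\tilde\pi_\iota$ does not depend on $\iota$. We work in the
quotient of the group algebra in which the central element acts as
$-1$, with the scalar product for which lifts of distinct permutations
are orthonormal. Let $\chi$ be the sign character if $\sigma$ is even,
and the trivial character otherwise. The operator
$\mathsf P(a)=\frac1{N!}\sum_\gamma\chi(\gamma)\,\tilde\gamma a\tilde\gamma^{-1}$
is an orthogonal projection commuting with $Y$. By Serre's theorem,
\[
|S_I|=N!\,|\langle\mathsf P\tilde\sigma,Y\tilde\sigma\rangle|
\le N!\,\|Y\|\,\langle\mathsf P\tilde\sigma,\tilde\sigma\rangle
\le z\,\|Y\|,
\]
where $\|Y\|$ is the operator norm.

If $N<2n_I$, there are at most $N^{n_I}e^{-(n_I-1)/4}$ injections,
and~\eqref{eq:signed} follows. Otherwise, sample $\iota$ by assigning
disjoint random pairs of points to the half-edges and choosing one
point from each pair. Condition on the pairs and on the first point
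$x_1$ of each cycle. The mean of $\tilde\pi_\iota$ is then a product of
$n_I-|I|\ge n_I/2$ factors $\frac12(a+b)$, with $a=[x_1,y]$ and
$b=[x_1,y']$. Since $(ab)^3=-1$, the eigenvalues of
$(a+b)^2=2+ab+(ab)^{-1}$ lie in $\{0,3\}$. Each factor thus has norm at
most $\sqrt3/2$, which proves~\eqref{eq:signed}.

Now let $I$ be the set of all vertices. M\"obius inversion over the
partitions of the set of strips, with~\eqref{eq:signed}
and~\eqref{eq:power}, bounds the signed number of connected surfaces by
$\cB(c_0N)^n$. In a connected surface, delete the strips with no zero
on their lower boundary. This makes all heights equal to $1$ and
preserves the parity. The number of ways to put a given set of strips
back depends only on $w$ and on this set, and is at most $z$. By
induction on $k$, the signed number of connected surfaces with all
heights $1$ is at most $e^{CK^{11}}(c_0N)^n$ in absolute value.

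This number is $\prod w_j^2$ times the signed number of pairs
$(D,\ell)$ with perimeters $w$. By~\eqref{eq:factor}, the signed
expectation in Lemma~\ref{lm:riemann} is therefore $O(e^{-cn})$ for
$k\le K$. Proposition~\ref{pr:tail} disposes of $k>K$.
\end{proof}

\section{Short cylinders and the end of the proof}\label{s:short}

\subsection{Removing the conditions on long faces}

Put $H=\sum_{w<\Lambda}1/w$, so that $\epsilon e^H\asymp L$. Let
\[
\Omega_v(W)=\sum_{m\ge1}\frac{v^m}{m!}
\sum_{\substack{l_1+\dots+l_m=W\\ l_i\ge\Lambda}}\frac1{l_1\cdots l_m},
\]
and let $\Omega^*_v(W)$ be the part of this sum with $m\le K$. For
$\epsilon W\le4n$, the $m$-th term is at most
$\Lambda^{-1}(C\log n)^m/m!$ in absolute value.

\begin{Lemma}\label{lm:omega}
For $n/4\le\epsilon W\le4n$ one has
$\Omega_1(W)=e^{-H}+O(e^{-\sqrt n})$, $\Omega_{-1}(W)=O(e^{-\sqrt n})$,
and
\[
\Omega^*_v(W)=e^{-vH}W^{v-1}\left(\frac1{\Gamma(v)}
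+\frac{vL}{\Gamma(v-1)\,\epsilon W}+O\Big(\frac{L^2}{n^2}\Big)\right).
\]
\end{Lemma}

\begin{proof}
The factor in front of the bracket has modulus at least
$\Lambda^{-1}n^{-C}$, so the terms with $m>K$ fit into the error. The
number $\Omega_v(W)$ is the coefficient of $t^W$ in $(1-t)^{-v}g(t)$,
where $g(t)=\exp(-v\sum_{w<\Lambda}t^w/w)$. We apply singularity
analysis~\cite{FO}. Write
\[
g(t)=e^{-vH}\big(1+v(\Lambda-1)(1-t)+(1-t)^2g_2(t)\big),
\]
where $g_2=O(\Lambda^2)$ for $|t-1|\le1/\Lambda$. The first two terms
give the stated main terms, by Stirling's formula and
$1/W\le\epsilon$. For the third, integrate over the circle $|t-1|=1/W$,
the two sides of the segment $[1+1/W,1+1/\Lambda]$, and the circle
$|t|=1+1/\Lambda$. The first two parts contribute
$O(|e^{-vH}W^{v-3}|\Lambda^2)$. The large circle contributes at most
$\Lambda^Ce^{-W/2\Lambda}\le e^{-\sqrt n}$. For $v=\pm1$ there is no
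cut, and only the large circle and the residue at $t=1$ remain.
\end{proof}

Put $\omega(W)=2\epsilon^{2\theta-1}e^{2\theta H}\,\Omega^*_v(W)$.

\begin{Proposition}\label{pr:free}
One has
\begin{equation}\label{eq:free}
\cZ(\bu)\simeq\E\Big[\sum_P\psi(P)\,\omega(N-|P|)\ ;\ \cN,\ F\le K^4\Big],
\end{equation}
where $P$ runs over the open pairings of all short faces into at most
$K$ pairs.
\end{Proposition}

\begin{proof}
Sum the formula of Lemma~\ref{lm:riemann} over $k\le2K$, and keep only
the pairings with at most $K$ short and at most $K$ long pairs. By
Proposition~\ref{pr:tail}, and Lemma~\ref{lm:riemann} for $u_h\equiv R$,
the result is $\simeq\cZ(\bu)$.

By~\eqref{eq:crude}, events of probability $e^{-L/20}$ do not matter.
In the quadratic case, an orientable foliation requires a splitting of
$X$ into two halves exchanged by both $\rho$ and $\alpha$. Then
$r\le n/2$, and the probability is at most $2^rn!/(2n-1)!!\le e^{-cn}$.
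So we may drop the condition of non-orientability. By
Proposition~\ref{pr:merge}, we may require on both sides
of~\eqref{eq:free} that all long faces lie in one component. At least
one long face exists. The surface is then connected exactly when the
pairing of the short faces is open.

For long $l$ we have $\psi(l)=l(u_1+O(e^{-L}))$. By
Proposition~\ref{pr:merge}, we may replace $T(s,l)$ by
$T_s(W)=T(s,(W,W))$, where $W=N-\sum s_i$. Indeed, the number of terms
and their coefficients are at most $\cB$. This gives
\begin{equation}\label{eq:merged}
\cZ(\bu)\simeq\sum_{j\le K}\frac{\theta^j}{j!}
\sum_{s_1,\dots,s_j<\Lambda}\ \prod_i\frac{\psi(s_i)}{s_i^2}
\sum_WT_s(W)\cdot\epsilon^{2\theta-1}\Omega^*_v(W),
\end{equation}
with $W$ restricted by $\cN$.

On the right of~\eqref{eq:free} the long faces are unconstrained,
except that their number is even. The same replacement turns it into
the sum in~\eqref{eq:merged}, with the last factor
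$\epsilon^{2\theta-1}\Omega^*_v(W)$ replaced by $\omega(W)$ times
\[
\tfrac12\big(\Omega_1(W)^2+\Omega_{-1}(W)^2\big)
\qquad\text{or}\qquad
\tfrac12\big(\Omega_1(2W)+\Omega_{-1}(2W)\big)
\]
in the Abelian and quadratic cases respectively. The restriction
$F\le K^4$ changes these expressions by $O(e^{-K^4})$. By
Lemma~\ref{lm:omega}, both equal $\frac12e^{-2\theta H}+O(e^{-K^4})$.
The other factors have total absolute value at most $e^{CK^3}$, so the
two sums agree up to a negligible term.
\end{proof}

\subsection{Patterns formed by short faces}

Let $\xi_3$ and $\xi_4$ be the proportions of half-edges lying at
vertices of valence $3$ and $4$.

\begin{Proposition}\label{pr:expansion}
One has $\cZ(\bu)/2n^{v-1}=\Pi(\bu)/\Gamma(v)+O(L^C/n)$. If $\mu=0$,
then
\[
\frac{\cZ(\bu)}{2n^{v-1}}=\frac{\Pi(\bu)}{\Gamma(v)}
+\frac{b_K(\xi_3,\xi_4)}n+O\Big(\frac{L^C}{n^2}\Big),
\]
where $b_K$ is a polynomial of degree at most $2$, with coefficients
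$O(L^C)$, depending only on $K$, $\theta$ and $\bu$.
\end{Proposition}

\begin{proof}
We remove by inclusion--exclusion the requirement in~\eqref{eq:free}
that $P$ contain all short faces. Thus we select an open pairing $P$ of
some short faces, with $j\le K$ pairs, and a set of $i\le K^4$ further
short faces, with the sign $(-1)^i$. The terms have total absolute
value at most $e^{CK^3}2^F$. Since
$\E[2^F;F>K^4]\le2^{-K^4}\E\,4^F$, Lemma~\ref{lm:faces} allows us to
drop the condition $F\le K^4$.

We may also require the selected faces to have degree at most $L^2$.
Indeed, a face of larger degree has at least $L^2/2$ distinct edges,
each longer than $1/\epsilon$ with probability at least $1/3$. It is
therefore short with probability at most $e^{-L}$.

Number and root the selected faces. Their sides form an abstract set
$Y$, of size at most $L^3$, with a successor permutation $\phi$. Let
$\tau$ be the partial involution of $Y$ recording which of these sides
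are matched to each other. Let $t$ be the number of its transpositions,
so that the selected faces have $m=|Y|-t$ edges. The \emph{pattern} of
the selection consists of $i$, $j$, the degrees, the signs and $\tau$.
Openness depends only on the pattern. The lengths are independent of
$\alpha$, so
\begin{equation}\label{eq:patterns}
\cZ(\bu)\simeq\sum_{\text{open patterns}}\cE\cdot
\frac{(-1)^i\theta^j}{i!\,j!\prod a_f}\,
\E\big[\psi(P)\,\omega(N-|P|)\ ;\ \cN\cap\mathcal S\big].
\end{equation}
Here $\cE$ is the expected number of occurrences of the pattern in the
random graph. The event $\mathcal S$ says that the selected faces are
short and that paired faces have equal lengths. Below, $b$ stands for
various quantities of size $O(L^C)$ that depend neither on $n$ nor on
the valences.
\smallskip

\noindent\textbf{Averaging $\omega$.}
Fix lengths satisfying $\mathcal S$ on the $m$ edges of the pattern.
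Then $\epsilon(N-|P|)=n+b+\zeta+O(n\epsilon)$, where $\zeta$ is a
centered sum of $n-m$ independent variables. Its variance is
$n+O(L^3)$, its third moment is $O(n)$, and its fourth moment is
$O(n^2)$. By Lemma~\ref{lm:omega} and Taylor's formula, the conditional
mean of $1_\cN\,\omega(N-|P|)$ is
\begin{equation}\label{eq:meanomega}
2n^{v-1}(\epsilon e^H)^{2\theta-v}
\left(\frac1{\Gamma(v)}+\frac bn+O\Big(\frac{L^C}{n^2}\Big)\right).
\end{equation}

\noindent\textbf{Weights of patterns.}
Define the weight of a pattern as
$\frac{(-1)^i\theta^j}{i!\,j!\prod a_f}\E[\psi(P);\mathcal S]$. Define
its absolute weight by omitting the sign and using $|\psi|$. Faces that
do not meet $\tau$ have independent lengths. The sum over the degree of
such a face is
\[
\sum_{a\ge1}\frac1a\binom{w-1}{a-1}(1-q)^aq^{w-a}=\frac{1-q^w}w .
\]
Also $\sum_{w<\Lambda}(1-q^w)/w=\log(\epsilon e^H)+O(\epsilon)$. So the
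patterns with $t=0$ have total absolute weight at most $L^C$, and the
restrictions on $i$, $j$ and the degrees affect their sum negligibly.
Their total weight is
\begin{equation}\label{eq:generic}
\simeq\exp\sum_{w<\Lambda}\left(\theta\,\psi(w)\frac{(1-q^w)^2}{w^2}
-2\theta\,\frac{1-q^w}w\right)
\simeq(\epsilon e^H)^{v-2\theta}\,\Pi(\bu).
\end{equation}
For the last step, write
$\frac{\psi(w)}w=\frac{u_1}{1-q^w}+\sum_{h\ge2}(u_h-u_1)q^{(h-1)w}$ and
use
\[
\sum_{w\ge1}q^{(h-1)w}\frac{(1-q^w)^2}w
=\log\frac{(1-q^h)^2}{(1-q^{h-1})(1-q^{h+1})}.
\]
This differs from $\log\frac{h^2}{h^2-1}$ by a second difference, with
step $\epsilon$, of $\log\frac{1-e^{-x}}x$. That function has an
integrable second derivative, so the errors add up to $O(\epsilon)$.

For general $t$, at most $2t$ pairs and unpaired faces meet $\tau$.
Their degrees, their signs and $\tau$ can be chosen in at most $L^{Ct}$
ways. Suppose that $j'$ pairs meet $\tau$. By openness we can choose
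one edge on each of them so that, crossing the chosen edges
successively, we always reach a face outside $P$. The $j'$ equalities
of lengths then determine the lengths of these edges from the others.
They therefore hold with probability at most $\epsilon^{j'}$, while
each factor $|\psi|$ is at most $CL/\epsilon$. The remaining faces are
summed as before. Hence the patterns with a given $t$ have total
absolute weight at most $L^{C(t+1)}$.
\smallskip

\noindent\textbf{Occurrences of patterns.}
An occurrence is given by an injection $x\colon Y\to X$, respecting
signs, such that
\[
x(\phi y)=\rho\,x(y')\iff y'=\tau y .
\]
Such an injection prescribes $m$ edges of $\alpha$ by
$\alpha x(y)=\rho^{-1}x(\phi y)$. These edges are present with
probability $\nu^{-m}(1+b/n+O(L^C/n^2))$.

The $2t$ arrows $\tau y\to\phi y$ split $Y$ into $|Y|-2t$ paths and some
cycles. A path must follow $\rho$, so it has at most $\nu$ positions. A
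cycle must go once around a vertex. It has at most $\nu$ positions,
none if its length is $2$, and at most $\mu$ if its length is $1$. If
$z$ cycles have length at least $3$, then $z\le2t/3$ and
\[
\cE\le2\max(1,\mu)^{2t}\,\nu^{z-t}.
\]
Since $\mu\le L$ and $t-z\ge t/3$, the sum of $\cE$ times the absolute
weight is $O(L^C/n)$ over all patterns with $t\ge1$. Over those with
$t-z\ge2$ it is $O(L^C/n^2)$. For $t=0$ we have $\cE=1+O(L^C/n)$. The
first assertion now follows from~\eqref{eq:patterns},
\eqref{eq:meanomega} and~\eqref{eq:generic}.

Let $\mu=0$. For $t=0$ we must exclude the relations $x(y)=x(y')$ and
$x(y)=\rho x(y')$ for $y\ne y'$. Each relation allowed by the signs
holds for a proportion $1/\nu$ of all maps $x$. Any two are
incompatible or independent, as all valences are at least $3$. The
Bonferroni inequalities give $\cE=1+b/n+O(L^C/n^2)$.

If $t-z=1$, then $(t,z)$ is $(1,0)$, $(2,1)$ or $(3,2)$. In a pattern
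that can occur, cycles then have length $3$ or $4$, and paths have at
most three points. A cycle has $\xi_3\nu$ or $\xi_4\nu$ positions. A
path with three points has $(1-\xi_3)\nu$ positions, and a shorter path
has $\nu$. Conflicts between different paths and cycles change $\cE$ by
$O(L^C/n^2)$. So, up to $O(L^C/n)$, the number $n\cE$ is a polynomial
of degree at most $2$ in $\xi_3,\xi_4$ that depends only on the
pattern. Collecting the terms of order $1/n$ in~\eqref{eq:patterns}
proves the second assertion.
\end{proof}

\subsection{The error term}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{th:Z}]
For $\mu\le n^\eta$ the claim is the first assertion of
Proposition~\ref{pr:expansion}. Let $\mu=0$. We bound $b_K$ by using
the fact that $\cZ(\bu)$ does not depend on $K$.

Given a large $K$, put $n=\lfloor K^{1/(2\eta)}\rfloor$. Both $K$ and
$2K$ lie in $[n^{2\eta},n^{3\eta}]$. Let $\xi=(\xi_3,\xi_4)$ be any
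point with $\xi_3,\xi_4\ge0$ and $\xi_3+\xi_4\le1$, where $\xi_3=0$ in
the Abelian case. There is a list of valences with $n$ edges, no poles
and $n-r$ even, whose proportions are $\xi+O(1/n)$. To build it, take
suitable numbers of vertices of valence $3$ and $4$, and put the
remaining half-edges into one or two larger vertices. Apply
Proposition~\ref{pr:expansion} to this list with $K$ and with $2K$.
Subtracting, we get
\[
|b_{2K}(\xi)-b_K(\xi)|=O(L^C/n)=O(1/K),
\]
uniformly in $\xi$ and $\bu$. Summing over $K=2^j$ shows that the
values $b_{2^j}(\xi)$ are bounded uniformly in $j$, $\xi$ and $\bu$.

Finally, for an arbitrary stratum with $\mu=0$ and $n$ large, apply
Proposition~\ref{pr:expansion} with $K$ a power of $2$ in
$[n^{2\eta},n^{3\eta}]$.
\end{proof}

\end{document}
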